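\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\del}{\partial}
\newcommand{\sg}{\operatorname{sg}}
\newcommand{\Flux}{\operatorname{Flux}}
\newcommand{\wt}[1]{\widetilde{#1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\begin{document}

\title{Positive monodromy, page genus, and capping off}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A contact 3-manifold is Stein fillable exactly when it is supported by an open book whose monodromy is a product of right-handed Dehn twists. We show that the pages of such an open book cannot always be taken to have genus at most one. This settles the version of the support genus problem for positive monodromies. Our examples include boundaries of products of two surfaces, and infinitely many hyperbolic integer homology spheres. The proof caps off the binding to obtain an elliptic surface, and then shows that no Stein filling of our examples fits inside an elliptic surface in the required way.
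\end{abstract}

\maketitle

\section{Introduction and Statement of Results}\label{intro}

Let $(Y,\xi)$ be a closed, connected, cooriented contact 3-manifold. Call an open book $(S,\phi)$ \emph{positive} if $\phi$ is a product of right-handed Dehn twists. The \emph{support genus} $\sg(\xi)$ of \cite{eo} is the least genus of a page among all open books supporting $\xi$. We write $\sg_+(\xi)$ for the least genus among the positive ones, so that $\sg(\xi)\leq\sg_+(\xi)$. The following facts place this invariant in context:

\begin{thm}[\cite{gi,lp,ao1}, \cite{we}, \cite{wa,bev,bw}]\label{known}\
\begin{enumerate}
\item $\sg_+(\xi)$ is finite if and only if $\xi$ is Stein fillable.
\item If $\xi$ is Stein fillable and $\sg(\xi)=0$, then $\sg_+(\xi)=0$.
\item There are open books of genus one, and of genus two, which are not positive but support Stein fillable contact structures.
\end{enumerate}
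\end{thm}

Etnyre \cite{et} found the first contact structures with $\sg(\xi)>0$, and pointed out that genus one might always suffice. Whether it does is the support genus problem \cite[Problem 3.45]{k3}. Recent work has eliminated the standard candidates for higher genus: connected sums are treated by Orbegozo Rodriguez and Stenhede \cite{os}, and Boothby--Wang structures and powers of a boundary twist by Stenhede \cite{st}. This paper is about the form that the problem takes for Stein fillable structures and the open books which certify their fillability:
\begin{center}
\emph{Does every Stein fillable contact structure satisfy $\sg_+(\xi)\leq 1$?}
\end{center}
We show that the answer is no. To our knowledge, no Stein fillable structure with $\sg_+(\xi)>1$ was previously known.

The examples in Theorem \ref{known}(3) concern one open book at a time. The difficulty here is to exclude all genus one open books at once, with no bound on the number of binding components. It would also not be enough to exclude a single Stein filling, since a positive factorization may describe any of the others.

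\subsection{Product case}
Let $F$ be a compact surface of genus $a$ with two boundary components, and let $A$ be a pair of pants. After rounding corners, $X_a=F\times A$ is a Stein domain. We denote its contact boundary by $(Y_a,\xi_a)$.

\begin{thm}\label{product}
If $a\geq 134$, then no open book of genus zero or one supporting the Stein fillable contact manifold $(Y_a,\xi_a)$ is positive. That is, $\sg_+(\xi_a)\geq2$.
\end{thm}

The constant $134$ comes from a crude signature estimate, which we have not tried to optimize.

\subsection{Hyperbolic case}
The proof of Theorem \ref{product} makes essential use of tori in $Y_a$. Nevertheless, the conclusion survives surgeries which destroy these tori. Call a Legendrian knot \emph{doubly stabilized} if it is obtained from another by one positive and one negative stabilization.

\begin{thm}\label{surgery}
Let $a\geq134$, and let $(Y,\xi)$ be obtained from $(Y_a,\xi_a)$ by a finite sequence of Legendrian surgeries on doubly stabilized knots. Then $\xi$ is Stein fillable and $\sg_+(\xi)\geq2$.
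\end{thm}

\begin{cor}\label{hyperbolic}
Infinitely many hyperbolic integer homology spheres carry a Stein fillable contact structure with $\sg_+(\xi)\geq2$.
\end{cor}

We make no claim about open books which are not positive, so these results do not decide \cite[Problem 3.45]{k3} itself. They show that each of our examples either has support genus at least two, or has no positive open book of minimal genus.

\subsection{Ingredients for the proofs}\label{ingred}
Baldwin \cite{b}, Hedden--Mark \cite{hm} and Reinoso \cite{r} constrain an open book by comparing it with the result of capping off binding components. In \cite{hm} and \cite{r}, the comparison becomes quantitative after passing to twisted coefficients, and ends in a lower bound for the rank of Floer homology. We also begin by capping off, but use a different measure of size. To bound it, we twist a symplectic form by a cohomology class which is nonzero on certain tori in $Y_a$.

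For a compact oriented 4-manifold $M$, let $e(M)$ be the largest number of disjoint, smoothly embedded spheres of square $-1$ in $M$, and set
$$c(M)=2\chi(M)+3\sigma(M),\qquad \delta(M)=c(M)+e(M).$$
The quantity $c$ is additive under gluing along closed 3-manifolds. If $M$ is closed and symplectic with $b^+>1$, then $\delta(M)$ is the square of the canonical class of its minimal model (see Theorem \ref{taubes}).

Capping off a positive genus one open book produces a closed manifold for which $\delta$ vanishes. This is the genus one counterpart of Etnyre's argument for planar open books \cite{et}, and we prove it in Section \ref{cappf}:

\begin{prop}\label{cap}
If $\sg_+(\xi)\leq1$, then $(Y,\xi)$ has a Stein filling $X$ with the following property. For any symplectic form making $X$ a strong filling of $\xi$, there is a symplectic embedding of $X$ in a closed symplectic manifold $Z$ such that:
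\begin{enumerate}
\item $H_2(X;\rr)\to H_2(Z;\rr)$ is injective and $b^+(Z\setminus X)>1$, and
\item $\delta(Z)=0$.
\end{enumerate}
\end{prop}

The main work of the paper is an inequality in the opposite direction, which we prove in Section \ref{boundpf}:

\begin{prop}\label{bound}
Let $X$ be any exact filling of $(Y_a,\xi_a)$, with $a\geq1$, embedded symplectically in a closed symplectic manifold $Z$. If $H_2(X;\rr)\to H_2(Z;\rr)$ is injective and $b^+(Z\setminus X)>1$, then
$$\delta(Z)\geq a-133.$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{product}]
Suppose that $\sg_+(\xi_a)\leq1$, and take $X\subset Z$ as in Proposition \ref{cap}. Stein fillings are exact, so Proposition \ref{bound} gives $0=\delta(Z)\geq a-133$.
\end{proof}

The closest precedents for Proposition \ref{bound} are the results of Usher \cite{u} and Li--Zhang \cite{lz} on minimality and Kodaira dimension of symplectic sums. Those concern manifolds which split along a circle bundle. The manifold $Y_a$ is not a circle bundle, but we will cut and reglue it along tori until it becomes one, without increasing $\delta(Z)$. We then discard the side containing $X$ and double the other side.

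Three of the techniques involved are borrowed. Making Lagrangian tori symplectic by a perturbation, in order to sum along them, is due to Gompf \cite{go}. Regluing is done with Eliashberg's fillings of symplectic fibrations \cite{el}. Doubling along a fiber in order to apply Taubes' inequality is modeled on an argument of Stipsicz \cite{sti}.

\section{The proof of Proposition \ref{cap}}\label{cappf}

We first record the results about symplectic 4-manifolds which are used throughout the paper.

\begin{thm}[\cite{t1,t2,li,fs,km}]\label{taubes}
Let $M$ be a closed symplectic 4-manifold with $b^+(M)>1$, obtained from a minimal one $M_0$ by $j$ blow-ups with exceptional classes $E_1,\dots,E_j$.
\begin{enumerate}
\item Every smoothly embedded sphere of square $-1$ represents some $\pm E_i$. In particular, $e(M)=j$.
\item $\delta(M)=c(M_0)\geq0$.
\item If $\Sigma\subset M$ is a connected surface of genus $g\geq1$ and square zero, then $\sum_i|E_i\cdot\Sigma|\leq 2g-2$.
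\end{enumerate}
\end{thm}

Part (3) is the adjunction inequality for the Seiberg--Witten basic classes $\pm K_{M_0}\pm E_1\pm\dots\pm E_j$.

A \emph{symplectic fibration} is an oriented 3-manifold fibered over $S^1$ by closed connected surfaces, together with a closed 2-form which is positive on the fibers. The kernel of the form is transverse to the fibers, and its first return map is an area-preserving diffeomorphism called the \emph{holonomy}. The conjugacy class of the holonomy determines the symplectic fibration, and reversing the orientation of the 3-manifold inverts the holonomy. Two symplectic manifolds can be glued along any orientation-reversing diffeomorphism of boundaries which preserves the restricted 2-forms.

\begin{thm}[Eliashberg {\cite[Theorem 1.1 and Section 3]{el}}; see also \cite{ao2}]\label{eli}\
\begin{enumerate}
\item Let $(S,\phi)$ support $(Y,\xi)$, and let $\omega$ be a closed 2-form on $Y$ which is positive on $\xi$. Let $W$ be the cobordism obtained by attaching page-framed 2-handles along the binding. Then $\omega$ extends to a symplectic form on $W$ for which the other end is a symplectic fibration, whose fibers are the capped-off pages.
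\item Let $L\to D^2$ be a Lefschetz fibration with closed fibers, nonseparating vanishing cycles and $H_1(L)=0$. Any 2-form making $\del L\to S^1$ a symplectic fibration extends to a symplectic form on $L$.
\item A symplectic fibration with fiber $\Sigma$ and Hamiltonian holonomy bounds a symplectic structure on $\Sigma\times D^2$.
\end{enumerate}
\end{thm}

Let $x,y$ be curves on the torus which meet once. The right-handed twists $D_x,D_y$ generate $SL_2(\zz)$ and satisfy $(D_xD_y)^6=1$, so every element of $SL_2(\zz)$ is a product of right-handed twists. By the classification of Kas and Moishezon (see \cite[Chapter 8]{gs}), a relatively minimal genus one Lefschetz fibration over $S^2$ with at least one singular fiber is an elliptic surface $E(s)$, with $12s$ singular fibers. We have $c(E(s))=0$, and $E(s)$ is minimal for $s\geq2$.

\begin{proof}[Proof of Proposition \ref{cap}]
Let $(S,\phi)$ be a positive open book of genus at most one supporting $\xi$. After positive stabilizations, we may assume the genus is exactly one. A null-homologous simple closed curve in $S$ bounds either a disk or a one-holed torus. The twist about it is therefore either trivial or a product of twelve right-handed twists about nonseparating curves. So $\phi$ has a positive factorization along homologically nontrivial curves. The associated Lefschetz fibration $X\to D^2$ is a Stein filling of $\xi$ \cite{lp,ao1}.

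Give $X$ any symplectic form making it a strong filling, and attach the cobordism $W$ of Theorem \ref{eli}(1). Smoothly, $X\cup W$ is a Lefschetz fibration over $D^2$ with closed fibers of genus one. Choose a positive factorization of the inverse of its monodromy, and append $(D_xD_y)^{18}$ to it. Let $L$ be the corresponding Lefschetz fibration. By Theorem \ref{eli}(2), the symplectic form extends over the closed manifold
$$Z=X\cup W\cup L.$$

The piece $L$ contains the complement of a fiber in $E(3)$, so $b^+(Z\setminus X)\geq4$. The manifold $P=W\cup L$ is obtained from $L$ by attaching 2-handles, so $H_1(P)=0$. Hence $H_3(Z,X;\rr)\cong H^1(P;\rr)=0$, and $H_2(X;\rr)$ injects into $H_2(Z;\rr)$.

Finally, $Z$ is a genus one Lefschetz fibration over $S^2$. If $n$ of its vanishing cycles become inessential after capping off, then $Z$ is diffeomorphic to $E(s)\#\,n\overline{\mathbb{CP}}{}^2$ for some $s\geq3$. So $c(Z)=-n$, and $e(Z)=n$ by Theorem \ref{taubes}(1).
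\end{proof}

\section{The proof of Proposition \ref{bound}}\label{boundpf}

We begin with a model for $(Y_a,\xi_a)$. Choose Weinstein structures on $F$ and $A$ whose Liouville forms are $\lambda_1=s_1\,d\theta_1$ and $\lambda_2=s_2\,d\theta_2$ near each boundary circle, where $\theta_i\in\rr/\zz$ and the boundary is $s_i=1$. Round each of the six corners of $F\times A$ along a regular arc $(s_1(t),s_2(t))$ from the line $s_2=1$ to the line $s_1=1$, with $s_1'\geq0$ and $s_2'\leq0$. Then $\xi_a$ is the kernel of $\alpha=(\lambda_1+\lambda_2)|_{Y_a}$.

The manifold $Y_a$ is a union of eleven pieces. Each piece has a map $\pi$ to $\rr/\zz$, and a vector field $v$ generating a free circle action with $d\pi(v)=1$:
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|c|c|c}
piece & number & $\pi$ & $v$ & Reeb direction\\ \hline
$F\times S^1$ & 3 & $\theta_2$ & $\del_{\theta_2}$ & $\del_{\theta_2}$\\
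$S^1\times A$ & 2 & $\theta_1$ & $\del_{\theta_1}$ & $\del_{\theta_1}$\\
corner $T^2\times I$ & 6 & $\theta_1+\theta_2$ & $\del_{\theta_2}$ & $-s_2'\del_{\theta_1}+s_1'\del_{\theta_2}$
\end{tabular}
\end{center}
On every piece, $\pi$ strictly increases along the Reeb flow. The pieces meet along twelve tori with coordinates $(\theta_1,\theta_2)$, which we call the \emph{cutting tori}. The form $d\alpha$ vanishes on each of them.

We will twice need the following standard consequence of positivity of intersections.

\begin{lem}\label{avoid}
Let $M$ be a closed symplectic 4-manifold, and let $U\subset M$ be a closed set which is a union of closed, connected, embedded curves of square zero, all holomorphic for one tame almost complex structure. Suppose each of these curves either has positive genus or meets another one. Let $E_1,\dots,E_k$ be pairwise orthogonal classes of symplectic exceptional spheres which pair trivially with all of the curves. Then the $E_i$ are represented by disjoint embedded symplectic spheres in $M\setminus U$.
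\end{lem}

\begin{proof}
Keep the almost complex structure $J$ fixed on $U$ and make it generic elsewhere. By Gromov compactness, $E_i$ is represented by a stable $J$-holomorphic curve of genus zero \cite{mc}. Each component pairs nonnegatively with every curve in $U$, so all of these pairings are zero. No component covers a curve in $U$, because that curve would have to be a sphere meeting none of the others. So every component is disjoint from $U$.

By genericity, each simple sphere in $M\setminus U$ has $c_1\geq1$. Since $c_1(E_i)=1$, there is just one nonconstant component and it is simple. It is embedded by the adjunction formula. Representatives of distinct $E_i$ are disjoint because $E_i\cdot E_j=0$.
\end{proof}

Next, we show that all exact fillings of $Y_a$ resemble $X_a$. Much finer statements follow from the work of Lisi, Van Horn-Morris and Wendl \cite{lvw}, but what we need has a short proof.

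\begin{lem}\label{fillings}
If $X$ is an exact filling of $(Y_a,\xi_a)$, then $c(X)=4a$, and every cutting torus is nonzero in $H_2(X;\rr)$.
\end{lem}

\begin{proof}
Cap off $F$ and $A$ with disks, so that $X_a\subset\Sigma_a\times S^2$ with a product symplectic form. The closure $N$ of the complement of $X_a$ is a regular neighborhood of a curve $D$. This curve consists of three disjoint surfaces $C_1,C_2,C_3$ of genus $a$ and two disjoint spheres $f_1,f_2$. All have square zero, and $C_j\cdot f_i=1$. After rescaling $X$ and adding a collar, we can form the closed symplectic manifold $V=X\cup N$. Its symplectic form is exact on $V\setminus D$, which deformation retracts to $X$.

By McDuff's theorem \cite{mc}, $V$ is an $m$-fold blow-up of an $S^2$-bundle over a surface of some genus $b$, with fiber class $f=[f_1]$. Let $E_1,\dots,E_m$ be the exceptional classes, and set $m_i=C_1\cdot E_i$. Since $C_1\cdot f=1$, the projection of $C_1$ to the base has degree one. So $b\leq a$, and $H_1(C_1)\to H_1(V)$ is onto. On the other hand, the adjunction formula gives
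$$2a-2=2b-2-\sum_i m_i(m_i-1).$$
Therefore $b=a$, and each $m_i$ is $0$ or $1$.

The intersection form on $f^\perp$ is negative semidefinite, with radical spanned by $f$. The classes $[C_j]-[C_1]$ and $[f_2]-f$ lie in $f^\perp$, have square zero, and are orthogonal to $C_1$. Hence they vanish. If $m>0$, then one of the exceptional classes $E_1$ and $f-E_1$ is orthogonal to $C_1$, and thus to every component of $D$. Lemma \ref{avoid} then gives a symplectic sphere in $V\setminus D$, which contradicts exactness.

So $m=0$ and $c(V)=c(\Sigma_a\times S^2)$. By additivity, $c(X)=c(X_a)$. We have $\chi(X_a)=2a$, and the intersection form of $X_a$ vanishes because $A$ is planar. This proves that $c(X)=4a$.

Now let $T$ be a cutting torus. It bounds a solid torus in $N$. If it were also zero in $H_2(X;\rr)$, then it would be the image of some $u\in H_3(V;\rr)$ under the Mayer--Vietoris boundary map. For every 1-cycle $\gamma$ in $Y_a$, we would then have $T\cdot\gamma=\pm u\cdot\gamma$. But $T$ is nonseparating in $Y_a$, so there is a $\gamma$ with $T\cdot\gamma=1$. Since $H_1(C_1)\to H_1(V)$ is onto, we can add a cycle in the interior of a piece $F\times S^1$ to make $\gamma$ null-homologous in $V$. This does not change $T\cdot\gamma$, and it makes $u\cdot\gamma=0$, which is a contradiction.
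\end{proof}

We now describe how to reglue the boundary of a symplectic manifold $(P,\omega)$. Suppose $G\subset\del P$ is a closed connected surface on which $\omega$ is an area form. The characteristic foliation $\ker(\omega|_{\del P})$ is transverse to $G$. Flowing along it gives a collar $G\times(-\epsilon,\epsilon)\subset\del P$ on which $\omega$ is pulled back from $G$. So we may cut $\del P$ along $G$ and reglue it by any area-preserving diffeomorphism $\psi$, and the result again carries a closed 2-form.

\begin{lem}\label{reglue}
Let $L$ be a symplectic manifold whose boundary is a symplectic fibration with fiber $G$ and holonomy $\psi$. Then the boundary sum $P\natural L$, formed by identifying a neighborhood of $G$ in $\del P$ with a neighborhood of a fiber in $\del L$, is symplectic. Its boundary, with the restricted 2-form, is obtained from $\del P$ by regluing along $G$ by $\psi$.
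\end{lem}

\begin{proof}
By the neighborhood theorem for hypersurfaces, $G$ has a neighborhood in each of $P$ and $L$ which is the symplectic product of $G$ with a half-disk. Join the two half-disks by a band, extend the area form over the band, and take the product with $G$. On the product of $G$ with any arc, the symplectic form is pulled back from $G$. So the new boundary is $\del P$ cut along $G$, with $\del L$ cut along a fiber inserted in the gap. Following the characteristic foliation across the inserted part gives $\psi$.
\end{proof}

On the other side of the hypersurface, we will only need smooth information.

\begin{lem}\label{sum}\
\begin{enumerate}
\item If $L\to D^2$ is a Lefschetz fibration with $k$ critical points, then any boundary sum $X\natural L$ along a fiber satisfies $c(X\natural L)\geq c(X)-k$.
\item Let $M$ be closed and symplectic with $b^+(M)>1$, and let $M'$ be a symplectic sum of $M$ and $E(s)$, with $s\geq2$, along a symplectic torus of square zero $T\subset M$ and a fiber. Then $\delta(M')\leq\delta(M)$.
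\end{enumerate}
\end{lem}

\begin{proof}
In (1), the manifold $X\natural L$ is obtained from $X$ by attaching $k$ 2-handles. This raises $\chi$ by $k$ and lowers $\sigma$ by at most $k$.

In (2), we have $c(M')=c(M)$. Blow down symplectic exceptional spheres in $M\setminus T$ until none remain. If this takes $j$ steps, then $j\leq e(M)$. Usher's theorem \cite[Theorem 1.1]{u} says that a symplectic sum along surfaces of positive genus is minimal, provided that neither complement contains a symplectic exceptional sphere and neither summand is an $S^2$-bundle with the surface as a section. So $M'$ is diffeomorphic to a $j$-fold blow-up of a minimal symplectic manifold, and $e(M')=j$ by Theorem \ref{taubes}(1).
\end{proof}

The last ingredient is a lower bound for manifolds whose boundary is fibered.

\begin{lem}\label{double}
Let $P$ be a compact connected symplectic 4-manifold with $b^+(P)>1$. Suppose $\del P$ is a symplectic fibration whose fiber $\Sigma$ has genus $g\geq2$ and whose holonomy is smoothly isotopic to the identity. Then $\delta(P)\geq1-g$.
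\end{lem}

\begin{proof}
By Moser's theorem, the holonomy $H$ lies in the identity component of the area-preserving diffeomorphism group. On this component, the flux homomorphism to $H^1(\Sigma;\rr)$ is equivariant under conjugation, and its kernel is the Hamiltonian group (see \cite[Section 3]{el}). Choose an area-preserving diffeomorphism $\iota$ of $\Sigma$ acting by $-1$ on $H^1(\Sigma;\rr)$. Then
$$\Flux(\iota H^{-1}\iota^{-1})=\Flux(H),$$
so $\iota H^{-1}\iota^{-1}$ and $H$ differ by a Hamiltonian diffeomorphism.

By Theorem \ref{eli}(3) and Lemma \ref{reglue}, a boundary sum of $P$ with $\Sigma\times D^2$ gives a second symplectic structure on $P$, with boundary holonomy $\iota H^{-1}\iota^{-1}$. The boundaries of the two structures are oppositely oriented copies of the same symplectic fibration. Gluing them gives a closed symplectic manifold $M=P\cup P$ with $b^+(M)>1$ and $c(M)=2c(P)$.

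A thin closed collar $U$ of the gluing hypersurface is fibered by symplectic copies of $\Sigma$. These are all holomorphic for a suitable tame almost complex structure. By Theorem \ref{taubes}(3), at most $2g-2$ of the exceptional classes of $M$ pair nontrivially with $\Sigma$. By Lemma \ref{avoid}, the rest are represented by disjoint spheres in $M\setminus U$, and each such sphere lies in one of the two copies of $P$. Hence $e(M)\leq2e(P)+2g-2$. Theorem \ref{taubes}(2) now gives
$$0\leq\delta(M)\leq2\delta(P)+2g-2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{bound}]
Because $X$ is exact, we can shrink it along its Liouville flow and rescale the symplectic form $\omega$ of $Z$ so that $\omega|_{\del X}=d\alpha$. This preserves the hypotheses. Let $P$ be the closure of $Z\setminus X$.

\smallskip
\noindent\emph{Step 1: twisting the symplectic form.}
By Lemma \ref{fillings} and the injectivity hypothesis, every cutting torus is nonzero in $H_2(Z;\rr)$. Choose a closed 2-form $\zeta$ on $Z$ with nonzero integral over each of them. After adding an exact form, we may assume that $\zeta$ restricts to a constant multiple of $d\theta_1\wedge d\theta_2$ on each one.

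Replace $\omega$ by $\omega+\epsilon\zeta$, where $\epsilon>0$ is small. The new form is symplectic. It restricts to a nonzero constant multiple of $d\theta_1\wedge d\theta_2$ on each cutting torus, so every element of $SL_2(\zz)$ is area-preserving there. Its characteristic foliation on $Y_a$ is close to the Reeb foliation, so $\pi$ still strictly increases along it on each of the eleven pieces.

\smallskip
\noindent\emph{Step 2: regluing the hypersurface.}
Cut $Y_a$ along the twelve cutting tori. Reglue each corner piece to its two neighbors by the maps
\begin{align*}
\psi_1(\theta_1,\theta_2)&=(\theta_1,\ \theta_1+\theta_2)&&\text{to the piece }F\times S^1,\\
\psi_2(\theta_1,\theta_2)&=(\theta_1+\theta_2,\ -\theta_1)&&\text{to the piece }S^1\times A,
\end{align*}
and call the result $Y'$. Both maps lie in $SL_2(\zz)$, and the table shows that they match up the maps $\pi$ and the vector fields $v$ on the two sides. So $Y'$ is homeomorphic to $\Sigma\times S^1$, with $\pi$ the projection to $S^1$. The connected surface $\Sigma$ is the union of three copies of $F$, two copies of $A$ and six annuli. Thus $\chi(\Sigma)=-6a-2$, and $\Sigma$ has genus
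$$g=3a+2.$$

The map $\pi:Y'\to S^1$ is continuous, and on each closed piece it is smooth with positive derivative along the characteristic foliation. Near each cutting torus, smooth it in the characteristic direction, keeping this derivative positive. The result is a submersion homotopic to $\pi$ whose fibers are transverse to the characteristic foliation. This makes $Y'$ a symplectic fibration. On fundamental groups, the submersion induces the projection $\pi_1(\Sigma)\times\zz\to\zz$. So its fiber has genus $g$, and its holonomy induces an inner automorphism of $\pi_1(\Sigma)$. The holonomy is therefore isotopic to the identity.

\smallskip
\noindent\emph{Step 3: realizing the regluing in dimension four.}
For each cutting torus $T$, the regluing of $\del P$ is by one of the maps $\psi_1^{\pm1},\psi_2^{\pm1}$. Choose a positive factorization of this map, append $(D_xD_y)^{12}$, and let $L_T\to D^2$ be the corresponding genus one Lefschetz fibration. By Theorem \ref{eli}(2), $L_T$ has a symplectic form whose boundary holonomy is exactly the required map. Let $\wt P$ be the boundary sum of $P$ with all twelve $L_T$. By Lemma \ref{reglue}, $\wt P$ is symplectic and its boundary is the symplectic fibration of Step 2. It contains $P$, so Lemma \ref{double} gives
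\begin{equation}\label{Pside}
\delta(\wt P)\geq1-g=-3a-1.
\end{equation}

The maps $\psi_1^{\pm1}$ are Dehn twists. The maps $\psi_2^{\pm1}$ have trace one, so they are conjugate to $D_xD_y$ or its inverse. Since $(D_xD_y)^6=1$, each of these four maps is a product of at most eleven right-handed twists. So for each $T$, there is a genus one Lefschetz fibration $L_T^*\to D^2$ with at most eleven critical points and $\del L_T^*=-\del L_T$. The union $L_T^*\cup L_T$ is an elliptic surface $E(s_T)$ with $s_T\geq2$.

Let $\wt Z$ be the fiber sum of $Z$ with these twelve elliptic surfaces. Here each $T\subset Y_a$ is identified with a fiber in $\del L_T$, and the normal framings are chosen to match $X$ with $L_T^*$ and $P$ with $L_T$. Then $\wt Z$ splits along $Y'$ as $\wt X\cup\wt P$, where $\wt X$ is the boundary sum of $X$ with the twelve $L_T^*$. By Lemmas \ref{fillings} and \ref{sum}(1),
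\begin{equation}\label{Xside}
c(\wt X)\geq c(X)-12\cdot11=4a-132.
\end{equation}

\smallskip
\noindent\emph{Step 4: comparing the two sides.}
The cutting tori are disjoint symplectic tori of square zero in $Z$. Gompf's construction \cite{go} allows any choice of normal framing, so $\wt Z$ is diffeomorphic to the result of twelve successive symplectic sums. Lemma \ref{sum}(2) gives $\delta(Z)\geq\delta(\wt Z)$. We also have $e(\wt Z)\geq e(\wt P)$. Combining these with \eqref{Pside} and \eqref{Xside}, we find
\begin{align*}
\delta(Z)&\geq c(\wt X)+c(\wt P)+e(\wt Z)\\
&\geq c(\wt X)+\delta(\wt P)\\
&\geq(4a-132)-(3a+1)\\
&=a-133.\qedhere
\end{align*}
\end{proof}

\begin{rem}
The injectivity hypothesis cannot be dropped. The pair of pants embeds in a torus, so after rescaling, $X_a$ embeds symplectically in $\Sigma_a\times T^2$, which has $\delta=0$. In this embedding one boundary circle of $A$ bounds a disk, and the corresponding cutting tori are null-homologous.
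\end{rem}

\section{Applications}\label{app}

\subsection{Legendrian surgeries}
Proposition \ref{bound} applies whenever a filling of $Y_a$ appears as a subdomain of a larger filling. The following theorem of Christian and Menke forces this to happen.

\begin{thm}[\cite{cm}]\label{menke}
Let $(Y',\xi')$ be the result of Legendrian surgery on a doubly stabilized knot $K\subset(Y,\xi)$. Up to deformation, every exact filling of $(Y',\xi')$ is obtained from an exact filling of $(Y,\xi)$ by attaching a Weinstein 2-handle along $K$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{surgery}]
Legendrian surgery preserves Stein fillability. Suppose that $\sg_+(\xi)\leq1$, and let $X'$ be the Stein filling given by Proposition \ref{cap}. Apply Theorem \ref{menke} once for each surgery. After a deformation of its symplectic form, $X'$ is then obtained from an exact filling $X$ of $(Y_a,\xi_a)$ by attaching 2-handles. In particular, $H_2(X;\rr)\to H_2(X';\rr)$ is injective.

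Embed $X'$, with the deformed form, in a closed manifold $Z$ as in Proposition \ref{cap}. Then $X\subset Z$ satisfies the hypotheses of Proposition \ref{bound}, so $0=\delta(Z)\geq a-133>0$. This is a contradiction.
\end{proof}

\subsection{Hyperbolic homology spheres}

\begin{proof}[Proof of Corollary \ref{hyperbolic}]
Fix $a\geq134$. Since the intersection form of $X_a$ vanishes, there is an exact sequence
$$0\to H^2(X_a)\to H_1(Y_a)\to H_1(X_a)\to0.$$
So $H_1(Y_a)$ is free, of some rank $b>0$.

Suppose that $Y$ has free first homology and that a knot $K\subset Y$ represents a primitive class. Some closed surface meets $K$ algebraically once, so the meridian of $K$ is null-homologous in the exterior. Any integer surgery on $K$ therefore has first homology $H_1(Y)/[K]$, which is free of rank one less. Every knot type has doubly stabilized Legendrian representatives. After $b-1$ Legendrian surgeries on such knots, we reach a contact manifold $Y$ with $H_1(Y)\cong\zz$.

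By a theorem of Myers \cite{my} and Thurston's hyperbolization theorem, a generator of $H_1(Y)$ is represented by a knot $K$ with hyperbolic exterior. Take a doubly stabilized Legendrian representative of $K$, and stabilize it $n$ more times. Legendrian surgery then gives an integer homology sphere to which Theorem \ref{surgery} applies. The surgery slopes are distinct as $n$ varies. By Thurston's hyperbolic Dehn surgery theorem, these manifolds are hyperbolic for large $n$, and their volumes converge to that of the exterior from below. So infinitely many of them are distinct.
\end{proof}

\section{Further Directions and Questions}\label{further}

Positivity of the monodromy enters the argument only in Proposition \ref{cap}. For an arbitrary genus one open book, capping off a filling still gives a closed symplectic manifold containing a symplectic torus of square zero. But the torus fibration need not extend across the filling, and so there is no reason for $\delta$ to vanish.

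The genus hypothesis enters in the same place. Lefschetz fibrations of genus two can have arbitrarily large $\delta$, so Proposition \ref{bound} does not obstruct them.

\begin{que}
What is the exact value of $\sg_+(\xi_a)$? Is there a Stein fillable contact structure with $\sg_+(\xi)>2$?
\end{que}

Our bound on $a$ loses something in Lemma \ref{sum}(1), and again in Lemma \ref{double}, where we allow $2g-2$ exceptional spheres to cross the hypersurface. It would be interesting to know how small an example can be.

\begin{que}
Does the boundary of the product of two pairs of pants admit a positive open book of genus one?
\end{que}

Finally, although the manifolds in Corollary \ref{hyperbolic} are atoroidal, the obstruction is carried by essential tori in their fillings. This suggests asking for examples whose fillings have no room for such tori.

\begin{que}
Is there a Stein fillable contact structure with $\sg_+(\xi)\geq2$ all of whose Stein fillings are negative definite? Is there one on an L-space?
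\end{que}

\end{document}
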